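\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\bt}{\bar\tau}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Large holes and the Gaspard--Nicolis relation]{Escape Rate Formulae for Billiards with Large Holes and the Gaspard--Nicolis Relation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study planar dispersing billiards with holes of any size, deterministic or random. Under a pressure gap condition we prove that the escape rate exists and is given by the escape rate formula. For scattering by finitely many equal discs, in arbitrary position, no condition is needed. We then prove the Gaspard--Nicolis relation for every finite horizon periodic Lorentz gas in the plane: the diffusion coefficient is the limit of $(L/\pi)^2$ times the difference between the Lyapunov exponent and the entropy of the orbits trapped in a slab of width $L$.
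\end{abstract}
\maketitle

\section{Introduction}
Cut a hole in the phase space of a chaotic system and stop every orbit that enters it. Three questions are basic \cite{DY}. Does the surviving mass decay at a definite exponential rate $\gamma$? Does it settle on a conditionally invariant measure? Does the \emph{escape rate formula} $\gamma=\lambda-h$ of \cite{ER,KG} hold, where $\lambda$ and $h$ are the positive Lyapunov exponent and the entropy of a measure on the trapped orbits?

In the absence of a Markov structure, most answers are perturbative. Keller and Liverani \cite{KL} computed the escape rate of a shrinking hole to first order. Bahsoun and Vaienti \cite{BV} did so for interval maps with random holes, and asked about higher dimensional systems. For Sinai billiards the three questions were answered for \emph{small} holes by Demers, Wright and Young \cite{DWY1,DWY2} and by Demers \cite{D}; see \cite{Ca} for linear response. Large holes have been treated for obstacles satisfying the no-eclipse condition \cite{LoM}, for Anosov maps with typical holes \cite{DW}, and for billiards whose holes open only at widely separated times \cite{DL2}. The survey \cite[Section 5.6]{DL3} records that a satisfactory theory for one billiard map with a large hole is missing.

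The best known physical application of open systems lies in this range. In 1990 Gaspard and Nicolis \cite{GN} placed a periodic Lorentz gas between absorbing walls at distance $L$. Equating the escape rate predicted by the diffusion equation with the one predicted by the escape rate formula, they obtained for the diffusion coefficient
\begin{equation}\label{GN}
D=\lim_{L\to\infty}\Big(\frac L\pi\Big)^2(\lambda_L-h_L).
\end{equation}
This identity founded the escape rate formalism of transport theory \cite{GD}, \cite[Section 5.1]{Det}. It can be checked by computation for multibaker maps, but to our knowledge it has not been proved for a billiard. Small hole theory does not apply, because the expected escape rate and the spectral gap of the closed system both have order $L^{-2}$. The invariance principle does not suffice either. It describes times of order $L^2$, whereas in \eqref{GN} time tends to infinity first.

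In the first part of this paper we remove the smallness assumption. We prove an alternative which holds for holes of every size. Either the total surviving mass decays at least as fast as a narrow beam around the least unstable surviving orbit, or all three questions have a positive answer, the second in the Ces\`aro sense. Random holes are included. As a consequence, the escape rate per collision exists, and is given by the variational form of the escape rate formula, for \emph{every} finite family of disjoint equal discs in the plane.

In the second part we prove \eqref{GN} for all planar finite horizon periodic Lorentz gases, together with its analogue for bounded Lipschitz domains. We also show that the survivors have a limiting distribution, whose macroscopic profile is the Dirichlet ground state, and that the rescaled leading resonances converge to the Dirichlet spectrum.

The main tool is a Banach space on which the essential spectral radius can be compared with the true survival rate. Our norms are a reduced, dual form of those of Demers, Liverani and Zhang \cite{DL1,DZ}, which were applied to open billiards in \cite{D}. They involve neither test functions nor homogeneity strips. The reason is that the inverse unstable Jacobian is Lipschitz along image curves, although its logarithm is not, so that variation estimates in the manner of Rychlik \cite{Ry} can replace distortion bounds. Gap conditions like ours are classical for interval maps \cite{BK,LM}, and one was used for closed billiards in \cite{BD2}.

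Section \ref{Open} treats large holes, and its main result is Theorem \ref{main1}. Section \ref{Lor} treats the Lorentz gas, and its main result is Theorem \ref{main2}.

\section{Escape Rate Formulae For Billiards With Large Holes}\label{Open}
\subsection{Notation}
For a complex function $\rho$ on a bounded interval, $\Var\rho$ is the essential variation of its extension by zero to $\mathbb R$. Thus $\Var(\rho\one_J)\le\Var\rho$ for every interval $J$. The coarea formula, applied to the positive and negative parts of $\operatorname{Re}\rho$ and $\operatorname{Im}\rho$, represents $\rho$ as a superposition of intervals:
\begin{equation}\label{cake}
\rho=\int c\,\one_J\,d\pi(c,J),\qquad |c|=1,\quad \int d\pi\le\Var\rho,\quad\int|J|\,d\pi\le2\|\rho\|_1 .
\end{equation}
We write $C$ for constants which do not depend on the number $n$ of iterates, and $C_n$ for those which may.

\subsection{Dispersing billiards}
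Let $Q$ be a flat two-torus with finitely many scatterers removed. We assume:

\noindent{\bf (O1)} The scatterers are closed, convex and disjoint, with $C^3$ boundaries of curvature $K\ge K_{\min}>0$.

\noindent{\bf (O2)} Every line in the plane meets the interior of a lifted scatterer.

The collision map $T$ acts on $M=\partial Q\times[-\pi/2,\pi/2]$ and preserves the probability $d\mu=c\cos\vf\,dr\,d\vf$. We use the maximum metric in the coordinates $x=(r,\vf)$, and write $x_i=(r_i,\vf_i)=T^ix$ and $K_i=K(r_i)$. The free path satisfies $0<\tau_{\min}\le\tau\le\tau_{\max}$. Put $\Lambda=1+2\tau_{\min}K_{\min}$. We use three standard facts.

\noindent(i) The set $\cS_1=\partial M\cup T^{-1}\partial M$ is a finite union of compact horizontal or decreasing curves, and off this set \cite{CM}
\begin{equation}\label{DT}
DT=\frac{-1}{\cos\vf_1}\begin{pmatrix}\tau K+\cos\vf&\tau\\ \tau KK_1+K\cos\vf_1+K_1\cos\vf&\tau K_1+\cos\vf_1\end{pmatrix}.
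\end{equation}
There $(r,r_1)$ are local coordinates, and $|d\vf|+|d\vf_1|+|d\tau|\le C(|dr|+|dr_1|)$.

\noindent(ii) For each $n$, the singularities of $T^n$ cut every sufficiently short unstable curve into at most $Cn$ pieces \cite{BSC1}, \cite[Lemma 5.2]{BD1}.

\noindent(iii) The finite partition $\cQ$ of $M\setminus\cS_1$ into connected components is a two-sided generator \cite[Section 3]{BD1}.

\subsection{Random holes}
Fix a set $\cS\supseteq\cS_1$ which is a finite union of compact, connected, non-increasing curves. Vertical segments are allowed. A function $w:M\to\mathbb C$ is an \emph{admissible weight} if it is bounded and, on $M\setminus\cS$, locally Lipschitz in the coordinates $(r,r_1)$ with a uniform constant. Let $\|w\|_*$ be the sum of this constant and $\|w\|_\infty$. Admissible weights form a Banach algebra, which contains $\tau$ and the Lipschitz functions.

A \emph{hole} is a set $H\subset M$ with $\partial H\subset\cS$, and its weight is $w=\one_{M\setminus H}$. Any finite union of boundary arcs and of entire scatterers defines a hole, for a suitable $\cS$. If a hole $H_\omega$ is drawn independently at each step, as in \cite{BV}, we take $w(x)=\operatorname{Prob}(x\notin H_\omega)$. This is admissible if there are finitely many holes, or if $H_\omega$ is an arc whose endpoints have bounded densities.

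\subsection{Transfer operator of the open system}
Set
$$UF=U_wF=w\cdot F\circ T,\qquad w^{(n)}=U^n1=\prod_{i<n}w\circ T^i,\qquad p_n=\int w^{(n)}d\mu .$$
In the examples, $p_n$ is the probability of surviving $n$ collisions. Define
$$\Theta=\lim_{n\to\infty}\Big(\sup_x\frac{|w^{(n)}(x)|}{\|DT^n(x)\|}\Big)^{1/n},$$
where $x_0,\dots,x_{n-1}\notin\cS$. We will see that the limit exists and that $\Theta\le\|w\|_\infty/\Lambda$.

An invariant probability $\nu$ is \emph{adapted} if $\log\dist(\cdot,\cS)\in L^1(\nu)$. Its entropy $h(\nu)$ and its exponent $\lambda(\nu)=\lim\frac1n\int\log\|DT^n\|\,d\nu$ are then finite. For $w\ge0$ let
\begin{equation}\label{P}
P=\sup\Big\{h(\nu)-\lambda(\nu)+\int\log w\,d\nu:\ \nu\text{ adapted}\Big\}.
\end{equation}
For a deterministic hole, $-P$ is the infimum of $\lambda-h$ over the adapted measures on the trapped set.

\subsection{Statement of the main result of section \ref{Open}}
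\begin{theorem}\label{main1}
Let $w\ge0$ be admissible. Then
\begin{equation}\label{sandwich}
P\le\liminf_{n\to\infty}\frac1n\log p_n\le\limsup_{n\to\infty}\frac1n\log p_n\le\max\{P,\log\Theta\}.
\end{equation}
Suppose in addition that

\noindent{\bf (G)} $\ \limsup_n p_n^{1/n}>\Theta$,

\noindent and put $\theta=e^P$. Then:
\begin{enumerate}
\item There are an integer $k\ge0$ and a sequence $c_n$, bounded away from zero, such that $p_n=n^k\theta^n(c_n+O(1/n))$. Here $c_n$ is a trigonometric polynomial, that is, a finite linear combination of sequences $\zeta^n$ with $|\zeta|=1$.
\item The supremum in \eqref{P} is attained at an ergodic measure.
\item Let $m_n=T^n_*(w^{(n)}\mu)/p_n$. Then $\sum_{i\le n}c_im_i/\sum_{i\le n}c_i$ converges weakly to a probability $m$ with $m(\cS)=0$ and $T_*(wm)=\theta m$.
\end{enumerate}
\end{theorem}

\begin{remark}
By \eqref{sandwich}, condition {\bf (G)} is equivalent to $P>\log\Theta$. It can therefore be verified by exhibiting one invariant measure, and it makes no reference to the size of the hole. A version of the first inequality in \eqref{sandwich} for deterministic holes is in \cite{DWY2}.
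\end{remark}

\begin{corollary}\label{discs}
Let $w=\one_{M\setminus H}$. Suppose that the scatterers which are not entirely absorbing are discs of one radius, and that the period two orbit between some closest pair of these discs avoids $H\cup\cS$. Then $\frac1n\log p_n\to P$, and the supremum in \eqref{P} is attained. In particular this holds for escape to infinity from any finite family of at least two disjoint equal discs in the plane.
\end{corollary}

If the orbit in Corollary \ref{discs} belongs to a horseshoe which avoids $H\cup\cS$, then {\bf (G)} holds as well. Indeed, the proof will show that its exponent is $-\log\Theta$, and the equilibrium state of a horseshoe is not periodic.

Hyperbolicity alone does not produce an escape rate, even for the maps of \cite{BV}.

\begin{proposition}\label{example}
There are a piecewise affine expanding map of $[0,1]$ with finitely many branches, preserving a mixing probability equivalent to Lebesgue measure, and a hole consisting of one interval, for which the escape rate does not exist.
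\end{proposition}

\subsection{Proof of Theorem \ref{main1}}
Consider a family of curves, indexed by $t$, so that $d\vf=V\,dr+\Delta\,dt$. Put
$$b=\tau(K+V)+\cos\vf,\qquad j=\frac{\cos\vf_1}{b}.$$
Formula \eqref{DT} gives $d\vf_1=V_1dr_1+\Delta_1dt$, with
\begin{equation}\label{rec}
dr=-j\,dr_1-\frac{\tau\Delta}{b}\,dt,\qquad V_1=K_1+j(K+V),\qquad\Delta_1=-\frac{\cos\vf}{b}\Delta .
\end{equation}
We write $V_i,\Delta_i,j_i$ for the values along an orbit, and $J_n=j_0\cdots j_{n-1}$. We always take $K_{\min}\le V\le\max K+1/\tau_{\min}$, a range which \eqref{rec} preserves.

Let $\cW$ be the set of graphs $W$ of functions $\vf_W:I\to(-\pi/2,\pi/2)$ whose slope $V$ lies in this range, is Lipschitz, and satisfies $|V'|\le B(K+V)^2$. Here $I$ is an open interval of the lifted coordinate $r$ on one scatterer, and $B$ is a large constant. Write $|W|=|I|\le\pi/K_{\min}$.

\begin{lemma}\label{geom}
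Along orbit segments which avoid $\cS$ the following hold.
\begin{enumerate}
\item $J_n\le C\Lambda^{-n}$, $\ C^{-1}\le J_n\|DT^n\|\le C$, and $|\partial V_n/\partial V_0|\le C\Lambda^{-n}$.
\item $|\Delta_n|\le\Lambda^{-n}|\Delta_0|$, and $|dx_i|\le C(|dr_n|+|\Delta_0||dt|)$ for $i\le n$. If $V_0$ is constant, $|dV_i|$ obeys the same bound as $|dx_i|$.
\item If $W\in\cW$, each component of $W\setminus\cS$ is mapped onto a curve of $\cW$ of length at most $C|W|^{1/2}$. On it $wj$ is a $C\|w\|_*$-Lipschitz function of $r_1$.
\item There is $N$ such that, for $W\in\cW$ and $0\le\eps\le1$, the points of $W$ within distance $\eps$ of $\cS$ form at most $N$ arcs of length at most $C\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $j(K+V)\le1/\tau$, we have
\begin{equation}\label{adapted}
K_1+V_1=2K_1+j(K+V)\ge\Lambda j(K+V).
\end{equation}
This bounds $J_n$. The matrix $(-1)^nDT^n$ has positive entries, so its norm is comparable to the length of the image of $(1,V)$, hence to $1/J_n$. Also $\partial V_1/\partial V=j\cos\vf/b\le j$. This proves (1).

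For (2), note that $b\ge\Lambda\cos\vf$, and solve the first relation of \eqref{rec} backwards from time $n$. By (1) the resulting series is geometric. For the slopes, solve $|dV_{i+1}|\le j_i|dV_i|+C(|dx_i|+|dx_{i+1}|)$ forwards.

On a component of $W\setminus\cS$ we have $|dr/dr_1|=j\le C$. Hence $\tau,\vf,\vf_1,K,K_1,V$ are uniformly Lipschitz in $r_1$. So is $j$, because $b\ge2\tau_{\min}K_{\min}$. Moreover $|V_1'|\le j^2|V'|+C$ with $C$ independent of $B$. By \eqref{adapted}, the image lies in $\cW$ if $B$ is large. If the image has length $\ell$, then $|W|\ge\int j\,dr_1\ge C^{-1}\int\cos\vf_1\,dr_1\ge C^{-1}\ell^2$. This proves (3).

Finally, let $S$ be a lift of one of the curves of $\cS$. Boundedly many such lifts come within distance $1$ of $W$. Since $S$ is connected and non-increasing, the set $S+[-\eps,\eps]^2$ contains, together with two points $y\le y'$ in the coordinatewise order, all points between them. The two coordinates of $y'-y$ cannot both exceed $2\eps$. This gives (4).
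\end{proof}

The \emph{$n$-pieces} of $W$ are the components $A$ of $W\setminus\bigcup_{i<n}T^{-i}\cS$. There are at most $(N+1)^n$ of them. On $W_A=T^nA\in\cW$ let $h_A$ be the map $r_n\mapsto r_0$, and let $g_A=(w^{(n)}J_n)\circ h_A$. Then
\begin{equation}\label{change}
\int_W\rho\,U^nF\,dr=\sum_A\int_{W_A}(\rho\circ h_A)\,g_A\,F\,dr .
\end{equation}
Put
$$G_n=\sup_{W,A}\|g_A\|_\infty,\qquad Z_n=\sup_W\sum_A\Var g_A .$$
The sequence $G_n$ is submultiplicative. By Lemma \ref{geom}(1), $\Theta$ exists and equals $\lim G_n^{1/n}\le\|w\|_\infty/\Lambda$. In Lemmas \ref{growth}--\ref{compact} the weight may be complex.

\begin{lemma}\label{growth}
$Z_n$ is finite and submultiplicative. Let $\vartheta>\Theta$. For each large $n$ there is $\ell_n>0$ such that $\sum_A\Var g_A\le\vartheta^n$ whenever $|W|\le\ell_n$. For such $n$ and all $m$,
\begin{equation}\label{Zrec}
Z_{m+n}\le\vartheta^nZ_m+C_n\sup_W\int_W|w^{(m)}|\,dr .
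\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{geom}(3), $\Var g_A\le2G_n+C_n|W_A|$. So $Z_n<\infty$. By \eqref{cake}, $\sum_A\Var((\rho\circ h_A)g_A)\le Z_n\Var\rho$. Taking for $\rho$ the weights of the $m$-pieces gives submultiplicativity.

The singularities of $T^n$ cut a short curve into at most $Cn$ arcs. Each of the first $n$ images of such an arc meets $\cS$ at most $N$ times. Hence there are at most $Cn(1+nN)$ pieces. As $|W_A|\to0$ uniformly when $|W|\to0$, the second claim follows.

Subdividing an arbitrary curve, we get $\sum_A\Var g_A\le\vartheta^n(1+|W|/\ell_n)$. By \eqref{cake}, $\sum_A\Var((\rho\circ h_A)g_A)\le\vartheta^n\Var\rho+C_n\|\rho\|_1$. Apply this to the weights of the $m$-pieces and sum.
\end{proof}

We now define the Banach space. Fix $\alpha\in(0,1)$ and put $\beta=\alpha/2$. For a bounded Borel function $F$ write $F(W)=\int_WF\,dr$, and set
$$|F|_0=\sup_W|F(W)|,\qquad\|F\|_u=\sup_W\frac{|F(W)|}{|W|^\alpha},\qquad\|F\|_s=\sup_{W\ne W'}\frac{|F(W)-F(W')|}{\|\vf_W-\vf_{W'}\|_\infty^\beta}.$$
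In the last supremum $W$ and $W'$ lie over the same interval. Let $\cB_0$ consist of the functions with $\|F\|:=\|F\|_u+\|F\|_s<\infty$. It contains the Lipschitz functions. Let $\cB=\cB^\alpha$ be the closure of its image in the Banach space of all functions on $\cW$ with finite norm. From \eqref{cake} and H\"older's inequality,
\begin{align}
\Big|\int_W\rho F\,dr\Big|&\le\min\big\{\Var\rho\,|F|_0,\ 2(\Var\rho)^{1-\alpha}\|\rho\|_1^\alpha\|F\|_u\big\},\label{test1}\\
\Big|\int_W\rho F\,dr-\int_{W'}\rho F\,dr\Big|&\le\Var\rho\ \|\vf_W-\vf_{W'}\|_\infty^\beta\|F\|_s.\label{test2}
\end{align}

\begin{lemma}\label{LY}
$U$ acts on $\cB$ with norm at most $C\|w\|_*$. We have
\begin{align}
|U^nF|_0&\le Z_n|F|_0,\label{LY0}\\
\|U^nF\|_u&\le2\|w\|_\infty^{\alpha n}\vartheta^{(1-\alpha)n}\|F\|_u+C_n|F|_0,\label{LY1}\\
\|U^nF\|_s&\le(1+nN)Z_n\Lambda^{-\beta n}\|F\|_s+C_n\|F\|_u.\label{LY2}
\end{align}
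In \eqref{LY1}, $\vartheta$ and $n$ are as in Lemma \ref{growth}. The other two inequalities hold for all $n\ge1$.
\end{lemma}
\begin{proof}
Let $F\in\cB_0$. Relations \eqref{change} and \eqref{test1} give \eqref{LY0}. With H\"older's inequality they also give
$$|U^nF(W)|\le2\Big(\sum_A\Var g_A\Big)^{1-\alpha}\big(\|w\|_\infty^n|W|\big)^\alpha\|F\|_u .$$
Thus $\|U^nF\|_u\le C_n\|F\|_u$ for every $n$. To obtain \eqref{LY1}, use the last display when $|W|\le\ell_n$ and \eqref{LY0} otherwise.

For \eqref{LY2}, let $W,W'$ lie over $I$, and let $\delta=\|\vf_W-\vf_{W'}\|_\infty$. If $|I|<\sqrt\delta$, or if $\delta$ exceeds a fixed small constant, then both $|U^nF(W)|$ and $|U^nF(W')|$ are at most $C_n\delta^\beta\|F\|_u$. Assume the contrary. The second derivatives are bounded, so the slopes of the two curves differ by at most $C\sqrt\delta$.

Join the curves by the graphs of $(1-t)\vf_W+t\vf_{W'}$, $0\le t\le1$. For this family $|\Delta_0|\le\delta$. Parametrize a level curve of $r_n$ by $t$. By Lemma \ref{geom}(2), every $x_i$ moves along it with speed less than $c\delta$, for a constant $c$, and $\vf_n$ moves with speed at most $\Lambda^{-n}\delta$.

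Call $r\in I$ \emph{good} if it is farther than $c\delta$ from the ends of $I$, and the orbit of $(r,\vf_W(r))$ is farther than $c\delta$ from $\cS$ at times $0,\dots,n-1$. By Lemma \ref{geom}(4), the good points of each $n$-piece form at most $1+nN$ intervals, and the other points of $I$ have total length at most $C_n\delta$. The level curve issued from a good point continues up to $t=1$.

So each good interval gives an interval $J$ of values of $r_n$, and two monotone inverse branches $h,h':J\to I$, for $W$ and $W'$, with $|h-h'|\le c\delta$. The two image curves $W_J,W'_J\in\cW$ lie over $J$, at distance at most $\Lambda^{-n}\delta$. Let $g,g'$ be their weights. Corresponding orbits are joined by paths of length $O(\delta)$ which avoid $\cS$, and their initial slopes differ by $O(\sqrt\delta)$. Hence \eqref{rec} and admissibility give $|g-g'|\le C_n\sqrt\delta$. Now
\begin{align*}
U^nF(W)-U^nF(W')={}&\sum_J\Big(\int_{W_J}gF-\int_{W'_J}gF\Big)+\sum_J\int_{W'_J}(g-g')F\\
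&+\int_W\Big(1-\sum_J\one_{h(J)}\Big)U^nF-\int_{W'}\Big(1-\sum_J\one_{h'(J)}\Big)U^nF .
\end{align*}
By \eqref{test2}, the first sum is at most $(1+nN)Z_n(\Lambda^{-n}\delta)^\beta\|F\|_s$. In each remaining integral the density has variation at most $C_n$ and $L^1$ norm at most $C_n\sqrt\delta$. By \eqref{test1}, these integrals contribute at most $C_n\delta^\beta\|F\|_u$. This proves \eqref{LY2}.

For $n=1$ the bounds on $\|UF\|_u$ and $\|UF\|_s$ are uniform over $\|w\|_*\le1$. Since $U_w$ is linear in $w$, its norm is at most $C\|w\|_*$.
\end{proof}

\begin{lemma}\label{compact}
Let $\theta_*=\lim Z_n^{1/n}$.
\begin{enumerate}
\item $|\mu(F)|\le C|F|_0$, and the unit ball of $\cB$ is totally bounded for $|\cdot|_0$.
\item If $F_i\in\cB_0$, $\sup_i\|F_i\|<\infty$, and $\int F_i\psi\,d\mu\to0$ for every bounded Borel $\psi$, then $|F_i|_0\to0$.
\item The essential spectral radius of $U$ is at most $\max\{\|w\|_\infty^\alpha\Theta^{1-\alpha},\ \theta_*\Lambda^{-\beta}\}$.
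\end{enumerate}
\end{lemma}
\begin{proof}
To bound $\mu(F)$, foliate $M$ by segments of slope $K_{\min}$. Let $\|F\|\le1$. Trimming a curve so that its interval has endpoints in $\eps\mathbb Z$ changes $F(W)$ by $O(\eps^\alpha)$. By the Arzel\`a--Ascoli theorem, the trimmed curves have a finite $\eps$-net. So finitely many values $F(W)$ determine all the others up to $O(\eps^\beta)$. This proves (1).

If the closure of $W$ misses $\partial M$, its vertical translates by less than a small $\eps$ belong to $\cW$. The average of $F_i$ over them equals $\int F_i\psi\,d\mu$ with $\psi$ bounded, and differs from $F_i(W)$ by $O(\eps^\beta)$. Hence $F_i(W)\to0$. Trimming extends this to all $W$, and (1) makes the convergence uniform.

For (3), apply Hennion's theorem \cite{He} to $U^n$ with the norm $\|\cdot\|_u+\eps\|\cdot\|_s$. Then let $\eps\to0$, $n\to\infty$ and $\vartheta\downarrow\Theta$.
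\end{proof}

From now on $w\ge0$.

\begin{lemma}\label{lower}
$\liminf\frac1n\log p_n\ge P$.
\end{lemma}
\begin{proof}
By ergodic decomposition it suffices to consider an ergodic adapted $\nu$ with $\log w\in L^1(\nu)$. Fix $\eps>0$ and take $V_0=K_{\min}$. Write $\cQ_n=\bigvee_{i<n}T^{-i}\cQ$. By the ergodic theorems and the Shannon--McMillan--Breiman theorem, for large $n$ there is a set $X$ with $\nu(X)>1/2$ on which
$$\nu(\cQ_n(x))\le e^{-n(h(\nu)-\eps)},\qquad w^{(n)}J_n\ge e^{n(\nu(\log w)-\lambda(\nu)-\eps)},$$
and on which $\dist(x_i,\cS)$ and $w(x_i)$ are at least $e^{-\eps n}$ for $0\le i\le n$.

Given $x\in X$, consider the vertical translates by $t$ of the segment of slope $K_{\min}$ through $x$. By Lemma \ref{geom}(2), we may vary $t$ and then $r_n$ by up to $e^{-2\eps n}$, while all $x_i$ and $V_i$ change by $O(e^{-2\eps n})$. The orbits obtained do not reach $\cS$, so their initial points lie in $\cQ_n(x)$. Each of the factors $w(x_i)$, $j_i$ and $\cos\vf_0$ is at least $C^{-1}e^{-\eps n}$ and changes by $O(e^{-2\eps n})$. Their product therefore changes by a factor of at most $2$. Since $dr\,d\vf=J_n\,dr_n\,dt$,
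$$\int_{\cQ_n(x)}w^{(n)}d\mu\ge C^{-1}e^{-5\eps n}\,w^{(n)}(x)J_n(x).$$
The set $X$ meets at least $\frac12e^{n(h(\nu)-\eps)}$ elements of $\cQ_n$. Sum over them and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We have $p_n\le CZ_n$. If $\theta_*\le\Theta$, then {\bf (G)} fails and Lemma \ref{lower} completes \eqref{sandwich}. Assume $\theta_*>\Theta$. We prove (1)--(3) with $\theta=\theta_*$, and show that $P\ge\log\theta$. Together with Lemma \ref{lower}, this gives the whole theorem.

\emph{Step 1: asymptotics of $p_n$.} By Lemma \ref{compact}(3), the essential spectral radius is less than $\theta$ for all small $\alpha$. Fix such an $\alpha$. By \eqref{LY0} no eigenvalue has modulus greater than $\theta$, and by \eqref{Zrec}, $\limsup|U^n1|_0^{1/n}=\theta$. So the spectral decomposition gives, for some $k\ge0$,
$$n^{-k}\theta^{-n}U^n1=\sum_{|\zeta|=1}\zeta^nF_\zeta+O(1/n)\quad\text{in }\cB,$$
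where the sum is finite and some $F_\zeta$ is nonzero. The left side is nonnegative. Taking Ces\`aro means, we get $|F_\zeta(W)|\le F_1(W)$, so $F_1\ne0$. If $\mu(F_1)$ vanished, the Ces\`aro means of the left side would tend to zero in $L^1(\mu)$, and Lemma \ref{compact}(2) would give $F_1=0$.

Hence $c_n=\sum_\zeta\zeta^n\mu(F_\zeta)$ has positive mean. Every window of a suitable fixed length then contains an $n$ with $c_n\ge\mu(F_1)/2$. Since $p_{n+1}\le\|w\|_\infty p_n$, we get $\liminf c_n>0$, and $\inf c_n>0$ by almost periodicity. This proves (1).

\emph{Step 2: neighbourhoods of $\cS$.} Add to $\cS$ a fine grid of horizontal and vertical lines, including those through the endpoints of its curves. This leaves $p_n$ unchanged and does not increase $\Theta$. So Step 1 applies to the new set with the same $\theta$, and a measure adapted to the new set is adapted to the old one. Each curve of $\cS$ divides each grid rectangle it enters into two parts. Let $\cP$ be the resulting finite partition of $M\setminus\cS$. A curve of $\cW$ meets each element of $\cP$ in a connected set. By induction, it meets each element of $\cP_n$ in at most one $n$-piece.

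Let $\psi_\eps=\min\{1,(2-\dist(\cdot,\cS)/\eps)^+\}$. By Lemma \ref{geom}(4), its restriction to any curve has variation at most $C$ and $L^1$ norm at most $C\eps$. Its restrictions to two curves at distance $\delta$ differ by at most $C\delta$ in $L^1$. By \eqref{test1} and \eqref{test2},
$$\|\psi_\eps F\|\le C\|F\|,\qquad|\psi_\eps F|_0\le C\eps^\alpha\|F\|.$$
The definition of the norms gives $\|G\|_{\cB^{\alpha/2}}\le C(\|G\|_{\cB^\alpha}|G|_0)^{1/2}$. Therefore
\begin{equation}\label{mult}
\|\psi_\eps F\|_{\cB^{\alpha/2}}\le C\eps^{\alpha/2}\|F\|_{\cB^\alpha}.
\end{equation}

\emph{Step 3: the conditionally invariant measure.} For $F\in\cB_0$, the sequence $n^{-k}\theta^{-n}\mu(U^nF)$ is bounded by $C\sup|F|$. So the peripheral part of the spectral expansion of $\mu(U^nF)$ on $\cB^{\alpha/2}$ contains no power of $n$ above $k$. The sequence thus has a Ces\`aro limit $\ell(F)$, namely the coefficient of $n^k\theta^n$. The functional $\ell$ is positive, $\ell(UF)=\theta\ell(F)$, and $|\ell(F)|\le C\|F\|_{\cB^{\alpha/2}}$.

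On Lipschitz functions, $\ell/\ell(1)$ defines a probability $m$, which is the limit in (3). By \eqref{mult}, $\ell(\psi_\eps)\to0$, so $m(\cS)=0$. If $\psi$ is Lipschitz, then so is $(1-\psi_\eps)U\psi$, while $|\psi_\eps U\psi|\le C\psi_\eps$. Hence $m(U\psi)=\ell(U\psi)/\ell(1)=\theta m(\psi)$. This proves (3).

\emph{Step 4: an adapted measure.} Let $\mathbb P_n=w^{(n)}\mu/p_n$ and $\nu_n=\frac1n\sum_{i<n}T^i_*\mathbb P_n$. Then
$$\sum_{n\ge1}np_n\nu_n(\psi_\eps)z^n=\mu\big((1-zU)^{-1}\,\psi_\eps\,zU(1-zU)^{-1}1\big).$$
Take the left resolvent on $\cB^{\alpha/2}$ and the right one on $\cB^\alpha$. This function is meromorphic in a disc of radius greater than $1/\theta$. Its poles have bounded order and belong to a fixed finite subset of the circle $|z|=1/\theta$. By \eqref{mult}, their principal parts have coefficients $O(\eps^{\alpha/2})$. Thus
$$n\theta^{-n}p_n\nu_n(\psi_\eps)=\sum_ln^lc_{l,n}+o(1),$$
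where the $c_{l,n}$ are trigonometric polynomials in $n$ of size $O(\eps^{\alpha/2})$. The left side is $O(n^{k+1})$, so the terms with $l>k+1$ vanish. By (1), $\limsup_n\nu_n(\psi_\eps)\le C\eps^{\alpha/2}$.

Let $\nu$ be a weak limit point of $\nu_n$. Then $\nu(\psi_\eps)\le C\eps^{\alpha/2}$. As $T$ is continuous off $\cS$, the measure $\nu$ is invariant, and it is adapted.

\emph{Step 5: its entropy.} Foliate $M$ by segments $W_y$ of slope $K_{\min}$, and put $q(y)=\int_{W_y}w^{(n)}\cos\vf\,dr$. The $y$-marginal of $\mathbb P_n$ has density proportional to $q$. Jensen's inequality gives $\int\log q\,d\mathbb P_n\ge\log p_n-C$.

Fix $\eta>0$. By Lemma \ref{geom}, the factor $w(x_i)j_i$ oscillates by at most $C\Lambda^{-(n-i)}$ on an $n$-piece $A$. So $\sup g_A\le C_\eta\prod_{i<n}(w(x_i)j_i+\eta)$ for every $x\in A$. The conditional $\mathbb P_n$-measure of $A\subset W_y$ is at most $C\sup g_A/q(y)$. Conditioning on $y$ does not increase entropy, so
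\begin{equation}\label{ent}
H(\mathbb P_n,\cP_n)\ge\log p_n-\int\sum_{i<n}\log(w(x_i)j_i+\eta)\,d\mathbb P_n-C_\eta .
\end{equation}

Let $V^{[l]}(x)$ be the slope at $x$ obtained from the slope $K_{\min}$ at $T^{-l}x$. It is continuous at $\nu$-almost every point. By Lemma \ref{geom}(1), it is within $C\Lambda^{-l}$ of a limit $V^u(x)$, and $|V_i-V^{[l]}(x_i)|\le C\Lambda^{-l}$ for $i\ge l$. If $j^u$ is the value of $j$ for the slope $V^u$, the same lemma gives $\lambda(\nu)=-\int\log j^u\,d\nu$.

The boundaries of the elements of each $\cP_l$ are $\nu$-null. Hence Misiurewicz's argument \cite[proof of Theorem 8.6]{Wa} gives $h(\nu)\ge\limsup\frac1nH(\mathbb P_n,\cP_n)$ along the subsequence defining $\nu$. Divide \eqref{ent} by $n$, replace $V_i$ by $V^{[l]}(x_i)$, and let $n$ and then $l$ tend to infinity. We obtain
$$h(\nu)+\int\log(wj^u+\eta)\,d\nu\ge\log\theta .$$
Letting $\eta\downarrow0$ gives $h(\nu)-\lambda(\nu)+\int\log w\,d\nu\ge\log\theta$. By Lemma \ref{lower}, equality holds and $P=\log\theta$. Almost every ergodic component of $\nu$ is adapted and attains $P$. This proves (2).
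\end{proof}

\begin{proof}[Proof of Corollary \ref{discs}]
Along a curve of $\cW$ put $\xi=\cos\vf\,|dr|$ and $\eta=(K+V)|dr|$. By \eqref{rec},
$$\xi_1=\xi+\tau\eta,\qquad\eta_1=\eta+2K_1\xi_1/\cos\vf_1 .$$
Among flights between equal discs, all these coefficients are smallest for a perpendicular flight of minimal length. As $\eta_n/\eta_0$ is comparable to $1/J_n$, we get $\log\Theta=-\lambda(\nu_0)$, where $\nu_0$ is the periodic measure in the statement. So $\log\Theta\le P$, and \eqref{sandwich} gives the limit. The supremum is attained at $\nu_0$ if $P=\log\Theta$, and by Theorem \ref{main1}(2) otherwise.

Given discs in the plane, place them in a large torus. Outside their convex hull add absorbing scatterers, so that {\bf (O2)} holds and every ray leaving the hull is absorbed before it reaches another copy of the hull. A shortest segment between two discs touches no third disc, since that disc would be closer to both. So the hypothesis is satisfied.
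\end{proof}

\begin{proof}[Proof of Proposition \ref{example}]
We blow up one orbit, as in Denjoy's construction. Let $E$ be a minimal interval exchange which is not uniquely ergodic \cite{Ke}. Choose $u$ such that two ergodic measures give different masses to $[0,u)$. Let $c=1/2$ on $[0,u)$ and $c=1/3$ elsewhere. Typical points of both measures are dense, and each Birkhoff sum of $\log c$ is locally constant off a finite set. By Baire's theorem there is an orbit $y_n=E^ny_0$, $n\ge0$, along which the averages of $\log c$ do not converge.

Define $l_{n+1}=c(y_n)l_n$, with $\sum_nl_n=1$. Let $I_n$ be the interval of length $l_n$ with left endpoint $\sum_{y_i<y_n}l_i$. Map $I_n$ onto $I_{n-1}$ for $n\ge1$, and $I_0$ onto $[0,1]$, by increasing affine maps. Cut $[0,1)\setminus\{y_0\}$ into finitely many intervals on which $E^{-1}$ is a translation and $c\circ E^{-1}$ is constant. For the $y_n$ in one of these, the maps $I_n\to I_{n-1}$ are restrictions of a single affine map of slope $2$ or $3$. So there are finitely many branches.

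The $I_n$ have full measure and form the Markov partition of an aperiodic, positive recurrent renewal chain. The map is therefore mixing for the invariant density proportional to $l_n^{-1}\sum_{i\ge n}l_i\in[1,2]$ on $I_n$. With the hole $I_0$, the mass surviving $n$ steps is $\sum_{i\ge n}l_i\in[l_n,2l_n]$, and $\frac1n\log l_n$ has no limit.
\end{proof}

\section{The Gaspard--Nicolis relation for the Lorentz gas}\label{Lor}
\subsection{The initial system}
Lift a table satisfying {\bf (O1)} and {\bf (O2)} to the plane, and take $\cS=\cS_1$. We express macroscopic positions in a basis of the period lattice. Fix $d\in\{1,2\}$, and label each lifted scatterer by the first $d$ coordinates of its cell. The Lorentz gas is the map
$$(x,a)\mapsto(Tx,a+\kappa(x))\quad\text{on }M\times\mathbb Z^d,$$
where $\kappa$ is bounded and constant on the elements of $\cQ$. For $d=1$ the particle moves on a cylinder. We write $\kappa_n,\tau_n,\psi_n$ for Birkhoff sums, and $\bt=\mu(\tau)$. We use two known results.

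\noindent{\bf (F1)} Under $\mu$, the process $n^{-1/2}\kappa_{\lfloor nt\rfloor}$ converges in law to a centred Brownian motion with positive definite covariance $\Sigma$ \cite{BS,BSC2}. By \cite{Zw}, the same holds under every probability absolutely continuous with respect to $\mu$.

\noindent{\bf (F2)} If $e^{i\xi\cdot\kappa}F\circ T=zF$ with $0\ne F\in L^2(\mu)$, then $\xi\in2\pi\mathbb Z^d$, $z=1$ and $F$ is constant. This is the aperiodicity of $\kappa$ \cite{SV}, combined with the mixing of $T$ \cite{CM}.

The \emph{diffusion matrix} is $D=\Sigma/(2\bt)$.

\subsection{Absorbing boundaries}
Let $\Omega\subset\mathbb R^d$ be a bounded connected open set with Lipschitz boundary. Let $0<E_1<E_2\le\cdots$ be the Dirichlet eigenvalues of $-\nabla\cdot D\nabla$ on $\Omega$. Let $\chi>0$ be the first eigenfunction, with $\int\chi=1$.

Put $\Omega_L=\mathbb Z^d\cap L\Omega$. The particle has unit speed, and is absorbed at its first collision with a scatterer whose label is not in $\Omega_L$. Start it from the normalized Liouville measure on the flights which leave scatterers labelled in $\Omega_L$. Let $\mathsf p_L(t)$ be the probability that it survives until time $t$.

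Let $\mu_L$ be the product of $\mu$ and the uniform probability on $\Omega_L$. Take $\alpha=1/2$ and $\mathbf B=\ell^\infty(\mathbb Z^d;\cB)$. On $\mathbf B$, both $\|\cdot\|$ and $|\cdot|_0$ include a supremum over the labels. Define
$$U_{L,s}F(x,a)=\one_{\Omega_L}(a)\,e^{s\tau(x)}F(Tx,a+\kappa(x)).$$

\subsection{Statement of the main result of section \ref{Lor}}
\begin{theorem}\label{main2}
For all sufficiently large $L$ the following hold.
\begin{enumerate}
\item The escape rate $\gamma_L=-\lim_{t\to\infty}\frac1t\log\mathsf p_L(t)$ exists.
\item The flow has an ergodic invariant probability $\hat\nu_L$, carried by the trapped orbits, with the following property. For every continuous function $f$ of position and velocity, the average of $f$ over $[0,t]$, conditioned on survival until $t$, converges in probability to $\hat\nu_L(f)$. The Lyapunov exponent $\lambda_L$ and the entropy $h_L$ of $\hat\nu_L$ satisfy
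$$\gamma_L=\lambda_L-h_L .$$
\item Under $\mu_L$, the law of the $n$-th collision, given that no earlier collision was absorbing, converges weakly to a conditionally invariant measure $m_L$.
\end{enumerate}
Moreover, as $L\to\infty$:
\begin{enumerate}
\setcounter{enumi}{3}
\item $L^2(\lambda_L-h_L)\to E_1$.
\item The image of $m_L$ under $(x,a)\mapsto(x,a/L)$ converges weakly to $\mu\otimes\chi(y)\,dy$.
\item List the eigenvalues $z_{L,1},z_{L,2},\dots$ of $U_{L,0}$ by decreasing modulus, with algebraic multiplicity. For each $i$, the eigenvalue $z_{L,i}$ exists and is isolated when $L$ is large, and $L^2(1-z_{L,i})\to\bt E_i$.
\end{enumerate}
\end{theorem}

For $d=1$ and $\Omega=(0,1)$ we have $E_1=D\pi^2$. This gives:

\begin{corollary}
The Gaspard--Nicolis relation \eqref{GN} holds for every periodic Lorentz gas satisfying {\bf (O1)} and {\bf (O2)}.
\end{corollary}

\subsection{Technical lemmas and the proof of Theorem \ref{main2}}
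We first need estimates which do not depend on $L$. For a word $\mathbf k=(k_0,\dots,k_{n-1})$, let $[\mathbf k]$ be the set on which $\kappa\circ T^i=k_i$ for all $i<n$.

\begin{lemma}\label{unif}
There are $C$ and $\sigma<1$ with the following properties. Let $F_{\mathbf k}\in\cB$ be indexed by the words of length $n$, and put $G=\sum_{\mathbf k}\one_{[\mathbf k]}F_{\mathbf k}\circ T^n$.
\begin{enumerate}
\item For $|s|\le1$, the weight $e^{s\tau}$ has $Z_n\le Ce^{|s|\tau_{\max}n}$, and
\begin{align*}
|e^{s\tau_n}G|_0&\le Ce^{|s|\tau_{\max}n}\max|F_{\mathbf k}|_0,\\
\|e^{s\tau_n}G\|&\le Ce^{|s|\tau_{\max}n}\big(\sigma^n\max\|F_{\mathbf k}\|+\max|F_{\mathbf k}|_0\big).
\end{align*}
\item If $X$ is a union of sets $[\mathbf k]$, then $|\one_XG|_0\le C|\one_X|_0^{1/2}\max\|F_{\mathbf k}\|$.
\item Let $\Phi_L$ be uniformly bounded functions, each depending on finitely many of the variables $\kappa\circ T^i$. If $\mu'(\Phi_L)\to c$ for every probability $\mu'\ll\mu$, then $|\Phi_L-c|_0\to0$.
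\end{enumerate}
\end{lemma}
\begin{proof}
The weights $w=e^{s\tau-|s|\tau_{\max}}$ satisfy $w\le1$, $\|w\|_*\le C$ and $G_n\le C\Lambda^{-n}$. So Lemmas \ref{growth} and \ref{LY} hold with $\vartheta=\Lambda^{-1/2}$ and with constants independent of $s$. By \eqref{Zrec}, their $Z_n$ are uniformly bounded.

The proof of Lemma \ref{LY} estimates each piece, or each matched pair of pieces, separately, and matched pieces have the same word. Hence \eqref{LY0}--\eqref{LY2} remain true when $F$ depends on the word, with maxima on the right. Choose $n_0$ so that the leading coefficients in \eqref{LY1} and \eqref{LY2} are at most $1/4$. For words of length $n_0$, and the norm $\|\cdot\|'=\|\cdot\|_u+\eps\|\cdot\|_s$ with $\eps$ small,
$$\|w^{(n_0)}G\|'\le\tfrac12\max\|F_{\mathbf k}\|'+C\max|F_{\mathbf k}|_0 .$$
Split a long word into blocks and iterate, using \eqref{LY0}. This proves (1).

For (2), apply \eqref{test1} to the pieces contained in $X$, and sum by the Cauchy--Schwarz inequality. For (3), take constant $F_{\mathbf k}$ in (1) to get $\sup_L\|\Phi_L\|<\infty$, and use Lemma \ref{compact}(2).
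\end{proof}

Let $\mathcal X$ be the space of bounded Borel functions on $\mathbb R^d$, with the supremum norm. Define uniformly bounded operators $R_L:\mathcal X\to\mathbf B$ and $S_L:\mathbf B\to\mathcal X$ by
$$R_Lf(x,a)=f(a/L),\qquad S_LF(y)=\mu\big(F(\cdot,\lfloor Ly\rfloor)\big).$$
Let $H_t$ be the heat semigroup of $\nabla\cdot D\nabla$ on $\mathbb R^d$, and let $\tilde UF(x,a)=F(Tx,a+\kappa(x))$.

\begin{lemma}\label{local}
We have $|(\tau_n/n-\bt)^2|_0\to0$. For fixed $\delta>0$ and $m=\lfloor\delta L^2/\bt\rfloor$,
$$\lim_{L\to\infty}\ \sup_{\|F\|\le1}|\tilde U^mF-R_LH_\delta S_LF|_0=0 .$$
\end{lemma}
\begin{proof}
Let $\mathcal U_\xi$ be the operator on $\cB$ with weight $e^{i\xi\cdot\kappa}$. It is analytic in $\xi$. By Lemmas \ref{compact} and \ref{unif}, it has bounded powers and essential spectral radius less than $1$. So for $|z|=1$ the Ces\`aro means of $z^{-n}\mathcal U_\xi^n$ converge to the spectral projection at $z$.

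Apply these means to $F\in\cB_0$. By von Neumann's theorem and {\bf (F2)}, they converge in $L^2(\mu)$ to $\mu(F)$ if $\xi\in2\pi\mathbb Z^d$ and $z=1$, and to zero otherwise. By Lemma \ref{compact}(2), the limit in $\cB$ is the same. Thus $\mathcal U_\xi$ has spectral radius less than $1$ for $\xi\notin2\pi\mathbb Z^d$, and $\mathcal U_0$ has a spectral gap, with projection $\Pi_0F=\mu(F)1$.

The function $\tau'=\tau-\bt=U_{\tau'}1$ lies in $\cB$ and has mean zero. For $i<l$,
$$(\tau'\circ T^i)(\tau'\circ T^l)=\mathcal U_0^i\,U_{\tau'}\,\mathcal U_0^{l-i-1}\tau',$$
which is exponentially small in $l-i$ in $\cB$. Summation gives the first claim.

By {\bf (F1)}, the leading eigenvalue of $\mathcal U_\xi$ near $\xi=0$ is $1-\frac12\xi\cdot\Sigma\xi+O(|\xi|^3)$. Put
$$Q_{m,k}F=\one_{\{\kappa_m=k\}}F\circ T^m=(2\pi)^{-d}\int_{[-\pi,\pi]^d}e^{-i\xi\cdot k}\,\mathcal U_\xi^mF\,d\xi .$$
Away from $\xi=0$ the integrand is exponentially small. Near zero, rescale $\xi$ by $\sqrt m$ and use dominated convergence, as in \cite{GH}. With $q_m$ the centred Gaussian density of covariance $m\Sigma$, this gives
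$$\sup_k\|Q_{m,k}-q_m(k)\Pi_0\|=o(m^{-d/2}).$$

Now $\tilde U^mF(\cdot,a)=\sum_kQ_{m,k}F(\cdot,a+k)$. For fixed $u$, replacing $Q_{m,k}$ by $q_m(k)\Pi_0$ in the range $|k|\le u\sqrt m$ costs $o(1)$. By Lemma \ref{unif}(2), the other terms contribute at most $C|\one_{\{|\kappa_m|>u\sqrt m\}}|_0^{1/2}$. By Lemma \ref{unif}(3) and {\bf (F1)}, this tends to zero when $m\to\infty$ and then $u\to\infty$. Finally, $\sum_kq_m(k)\mu(F(\cdot,a+k))=H_\delta S_LF(a/L)+o(1)$, uniformly in $a$ and $F$, by the smoothness of the Gaussian.
\end{proof}

Let $P_t$ be the semigroup of the Brownian motion with generator $\nabla\cdot D\nabla$, killed on leaving $\Omega$. We recall its standard properties; see \cite[Chapters 1 and 2]{CZ}. For $t>0$ it is a compact operator from $\mathcal X$ into the continuous functions vanishing off $\Omega$. It is norm continuous in $t$, and its nonzero eigenvalues are the $e^{-tE_i}$. By the exterior cone condition, the exit times from $\Omega$ and from $\bar\Omega$ agree almost surely, for every starting point in $\bar\Omega$. Hence the exit time is almost surely continuous as a function of the path.

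The next proposition passes from times of order $L^2$ to all times. Its point is that the convergence is in operator norm.

\begin{proposition}\label{norm}
Uniformly for $t=n\bt/L^2\in[1,2]$ and $0\le s\le2E_1/L^2$,
$$\lim_{L\to\infty}\big\|e^{-sn\bt}U_{L,s}^n-R_LP_tS_L\big\|_{\mathbf B\to\mathbf B}=0 .$$
\end{proposition}
\begin{proof}
Write $Y=e^{-s\bt}U_{L,s}$ and let $\|F\|\le1$. We first show, uniformly for $t\in[1/2,2]$, that
\begin{equation}\label{weak}
|Y^nF-R_LP_tS_LF|_0\to0 .
\end{equation}

We have $Y^nF-U_{L,0}^nF=(e^{s(\tau_n-n\bt)}-1)U_{L,0}^nF$, and $sn$ is bounded. Expand the integral of this function over a curve by \eqref{change}. By Lemma \ref{unif}(1), the variations of the resulting densities have a bounded sum. By Lemma \ref{local}, their $L^1$ norms have sum $o(1)$. So \eqref{test1} and the Cauchy--Schwarz inequality reduce \eqref{weak} to the case $s=0$.

Fix $\delta\in(0,1/4)$, and put $m=\lfloor\delta L^2/\bt\rfloor$ and
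$$\omega(\delta)=\sup_{1/2\le t\le2}\|P_{t-\delta}1-P_t1\|_\infty .$$
Then $\omega(\delta)\to0$ as $\delta\to0$, and $\|P_{t-\delta}H_\delta-P_t\|\le\omega(\delta)$. Let $X_a$ be the event that the first $i$ with $a+\kappa_i\notin\Omega_L$ lies in $[n-m,n)$. We claim that
\begin{equation}\label{wip}
\limsup_L\sup_a|\one_{X_a}|_0\le C\omega(\delta),\qquad|U_{L,0}^{n-m}R_Lf-R_LP_{t-\delta}f|_0\to0,
\end{equation}
uniformly in $t$, and in $f$ in any bounded equi-Lipschitz family. Labels outside $\Omega_L$ contribute zero. By compactness it suffices to consider sequences along which $t$ converges, $a/L$ converges in $\bar\Omega$, and $f$ converges locally uniformly. Along these, {\bf (F1)} and the continuous mapping theorem give convergence of the expectations, under every $\mu'\ll\mu$, to their Brownian values. Lemma \ref{unif}(3) then gives \eqref{wip}.

At the label $a$ we have $U_{L,0}^{n-m}\tilde U^mF-U_{L,0}^nF=\one_{X_a}\tilde U^nF$. By Lemma \ref{unif}(2), this has norm $|\cdot|_0$ at most $C\omega(\delta)^{1/2}+o(1)$. By Lemmas \ref{local} and \ref{unif}(1), we may replace $\tilde U^mF$ by $R_LH_\delta S_LF$ at a cost $o(1)$. The functions $H_\delta S_LF$ are bounded and equi-Lipschitz. So \eqref{wip} yields
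$$|U_{L,0}^nF-R_LP_{t-\delta}H_\delta S_LF|_0\le C\omega(\delta)^{1/2}+o(1).$$
Letting $\delta\to0$ proves \eqref{weak}.

Now let $t\in[1,2]$, put $f=P_tS_LF$, and fix an integer $l$. We have
$$Y^nF-R_Lf=Y^l(Y^{n-l}F-R_Lf)+(Y^l-1)R_Lf .$$
The element $Y^{n-l}F-R_Lf$ is bounded in $\mathbf B$. It tends to zero for $|\cdot|_0$, by \eqref{weak} and the continuity of $P_t$. By Lemma \ref{unif}(1), the first term has norm at most $C\sigma^l+o(1)$.

The functions $f$ are equicontinuous and vanish off $\Omega$. So at each label, $(U_{L,0}-1)R_Lf$ is a uniformly small function of $\kappa(x)$, and its norm is $o(1)$. Also $\|Y-U_{L,0}\|\le Cs$ by Lemma \ref{LY}. Hence the second term is $o(1)$ for fixed $l$. Let $l\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
\emph{The spectrum.} By equicontinuity, $\|S_LR_LP_t-P_t\|\to0$. We use the identity
$$(z-R_LP_tS_L)^{-1}=z^{-1}\big(1+R_LP_t(z-S_LR_LP_t)^{-1}S_L\big)$$
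and Proposition \ref{norm}. For $z$ at any fixed positive distance from the spectrum of $P_t$, they show that
$$(z-e^{-sn\bt}U_{L,s}^n)^{-1}=z^{-1}\big(1+R_LP_t(z-P_t)^{-1}S_L\big)+o(1).$$
The operators $R_LP_tS_L$ and $S_LR_LP_t$ have the same nonzero eigenvalues, with the same algebraic multiplicities. Integrate the resolvents around small circles, and recall that close projections have equal rank. It follows that, for each $i$ and large $L$, the first $i$ spectral values $z_1(s),\dots,z_i(s)$ of $U_{L,s}$ are isolated eigenvalues, and
\begin{equation}\label{eig}
e^{-sn\bt}z_i(s)^n=e^{-tE_i}+o(1),
\end{equation}
uniformly for $s$ and $t$ as in Proposition \ref{norm}. In particular $z_1(s)$ is simple and strictly dominant, and its projection is
\begin{equation}\label{proj}
\Pi=R_L\pi_1S_L+o(1),\qquad\pi_1f=\chi\,\frac{\int\chi f}{\int\chi^2}.
\end{equation}

Put $y=z_i(0)e^{\bt E_i/L^2}$. By \eqref{eig}, $y^n\to1$ uniformly for $L^2\le n\bt\le2L^2$. Taking quotients, $y^l\to1$ uniformly for $0\le l\le L^2/\bt-2$. This forces $y=1+o(L^{-2})$, which is (6).

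\emph{The limiting distribution.} By \eqref{proj}, $\mu_L(\Pi1)$ tends to a positive limit. As $\mu_L(U_{L,s}^n1)\ge0$ for all $n$, the eigenvalue $z_1(s)$ is positive, and it is the exponential growth rate of this sequence. For $s=0$ and Lipschitz $F$,
$$\lim_{n\to\infty}\frac{\mu_L(U_{L,0}^nF)}{\mu_L(U_{L,0}^n1)}=\frac{\mu_L(\Pi F)}{\mu_L(\Pi1)}=:m_L(F).$$
For $F(x,a)=\psi(x)f(a/L)$, with $\psi$ and $f$ bounded and Lipschitz, \eqref{proj} gives $m_L(F)\to\mu(\psi)\int f\chi$. This is (5).

For fixed $L$, we may regard $\one_{\Omega_L}e^{s\tau}$ as an admissible weight on a large finite cover of the table. There $\Theta\le e^{s\tau_{\max}}/\Lambda$, whereas $z_1(s)\to1$. So {\bf (G)} holds for large $L$, and Theorem \ref{main1} applies. Its part (3) shows that $m_L$ is conditionally invariant. This proves (3).

\emph{The escape rate formula.} The function $\log z_1(s)$ is increasing, with difference quotients in $[\tau_{\min},\tau_{\max}]$. By \eqref{eig},
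$$L^2\log z_1(s)=\bt\,(sL^2-E_1+o(1)).$$
So there is a unique $\gamma\in(0,2E_1/L^2)$ with $z_1(\gamma)=1$, and $L^2\gamma\to E_1$.

From now on $L$ is fixed and $w=\one_{\Omega_L}e^{\gamma\tau}$. Theorem \ref{main1}(2) provides an ergodic adapted measure $\nu$, necessarily carried by the trapped set, with
$$h(\nu)-\lambda(\nu)+\gamma\,\nu(\tau)=0 .$$
Let $\hat\nu_L$ be its normalized suspension. Then $\lambda_L=\lambda(\nu)/\nu(\tau)$, and $h_L=h(\nu)/\nu(\tau)$ by Abramov's formula. Hence $\gamma=\lambda_L-h_L$, and (4) follows. It remains to prove that $\gamma$ is the escape rate and that $\hat\nu_L$ describes the survivors.

Let $\psi$ be real and admissible. The operator with weight $we^{u\psi}$ is analytic in $u$. For small real $u$, its leading eigenvalue $\theta(u)$ is therefore analytic, and is the growth rate of $\int w^{(n)}e^{u\psi_n}d\mu_L$. By \eqref{sandwich}, $\log\theta(u)\ge u\,\nu(\psi)$, with equality at $u=0$. Thus
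\begin{equation}\label{deriv}
\log\theta(u)=u\,\nu(\psi)+O(u^2).
\end{equation}

Take $\psi=\tau$. The mass of $w^{(n)}\mu_L$ tends to a positive constant. By \eqref{deriv} and the exponential Chebyshev inequality, $\tau_n/n\to\nu(\tau)$ in probability under these measures. Given $\eps>0$, let $n=\lceil(1+\eps)t/\nu(\tau)\rceil$. For large $t$, most of the mass lies where $t+\tau_{\max}<\tau_n<(1+2\eps)t$. A particle starting anywhere on the first flight of such an orbit survives until $t$. Hence
\begin{equation}\label{low}
\mathsf p_L(t)\ge C^{-1}e^{-\gamma(1+2\eps)t}\quad\text{for large }t .
\end{equation}

Conversely, suppose that a particle survives until $t$, and let $n$ be the index of its next collision. Then $w^{(n)}=e^{\gamma\tau_n}$ and $t<\tau_n\le t+2\tau_{\max}$. The weight $we^{-\eps\tau}$ has growth rate less than $1$, so
$$\mathsf p_L(t)\le Ce^{-(\gamma-\eps)t}\sum_n\int w^{(n)}e^{-\eps\tau_n}d\mu_L\le C_\eps e^{-(\gamma-\eps)t}.$$
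This proves (1), with $\gamma_L=\gamma$.

Finally, let $f$ be Lipschitz and let $c>\hat\nu_L(f)$. Let $\psi$ be the integral of $f-c$ along one flight. Then $\psi$ is admissible and $\nu(\psi)<0$. By \eqref{deriv}, there are $u,\eps'>0$ such that the weight $we^{u\psi+\eps'\tau}$ has growth rate less than $1$. If a particle survives until $t$ and its average of $f$ exceeds $c$, then $\psi_n\ge-C$, with $n$ as above. This event has probability at most
$$Ce^{-(\gamma+\eps')t}\sum_n\int w^{(n)}e^{u\psi_n+\eps'\tau_n}d\mu_L\le C'e^{-(\gamma+\eps')t},$$
which is $o(\mathsf p_L(t))$ by \eqref{low}. Apply the same argument to $-f$, and approximate continuous functions uniformly by Lipschitz ones. This completes (2).
\end{proof}

\section{Discussion}
The formulae of \cite{KL,BV} describe the escape rate by perturbing a closed system. Theorem \ref{main1} needs no such comparison, and replaces smallness of the hole by condition {\bf (G)}. The only case in which it leaves the existence of the escape rate undecided is $P<\log\Theta$. Proposition \ref{example} shows that the rate can fail to exist for interval maps, and we do not know whether a billiard can behave in this way. A large hole may also split the trapped set into several components. For this reason Theorem \ref{main1} allows the factor $n^k$ and asserts only Ces\`aro convergence.

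In Theorem \ref{main2} the heat semigroup supplies the missing irreducibility, and no hypothesis beyond {\bf (O1)} and {\bf (O2)} remains. Our proof uses the finite horizon and is two-dimensional. For infinite horizon tables one expects escape from a bounded domain at a rate of order $L^{-2}\log L$. That question, raised in \cite[Open problem 7]{Det}, is not settled here.

\end{document}
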